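# Bourgain's embedding theorem is almost sharp for nonpositively curved targets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathsf c(n)$ be the largest distortion needed to embed an $n$-point metric space into a Hadamard space of one's choice. It was known that $\sqrt{\log n}\lesssim \mathsf c(n)\lesssim\log n$. We prove that $\mathsf c(n)\ge \log n/(\log\log n)^{1+o(1)}$, so the correct exponent of $\log n$ is $1$. The examples are graphs of maximum degree $3$. We also determine the exponent for every snowflake, and construct a bounded-degree graph whose compression exponent is zero in every Hadamard space.

## 1. Introduction

A *Hadamard space* is a complete CAT(0) space. For a finite metric space $Y$, let $\mathsf c(Y)$ be the infimum of the bi-Lipschitz distortions of its embeddings into Hadamard spaces. The target may depend on $Y$. Put
$$\mathsf c(n)=\sup_{|Y|=n}\mathsf c(Y).$$
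Determining the growth of $\mathsf c(n)$ is Bourgain's embedding problem in nonpositive curvature; see the discussion around Questions 5–7 in Eskenazis's Bourbaki report [Es]. Throughout, $\lesssim$ and $\asymp$ hide universal constants.

### Previous results

Bourgain's theorem [Bo] gives $\mathsf c(n)\lesssim\log n$, with a Hilbert space as target. For Hilbert targets, expanders show that this is sharp [LLR]. The expander argument extends to Hadamard manifolds and to spaces with restricted singularities [Wa, Gr, IN].

It fails for general Hadamard spaces, some of which contain expanders with bounded distortion (Gromov [Gr], Kondo [Ko]). Mendel and Naor [MN] constructed expanders with respect to certain spaces of this kind. Whether one family of graphs expands with respect to all Hadamard spaces is open.

To my knowledge, the best lower bound valid for all Hadamard targets was
$$\mathsf c(n)\gtrsim\sqrt{\log n},$$
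which follows from Enflo's argument for the Hamming cube [En1]. Eskenazis, Mendel and Naor [EMN] found a different obstruction, sharp metric cotype, and deduced that some metric spaces embed coarsely into no Hadamard space. Their $\ell_\infty$ grids give distortion of order $\sqrt{\log n/\log\log n}$, so the exponent is again $1/2$. These grids have unbounded degree, and [EMN] asks for an example of bounded geometry.

### New results

Write $\psi(n)=\log\log n\cdot(\log\log\log n)^{3/2}$.

**Theorem 1.** There are constants $c,C>0$ such that, for every sufficiently large $n$, there is a connected $n$-vertex graph $G$ of maximum degree $3$ with the following property. For every Hadamard space $(X,d)$ and every $1$-Lipschitz map $f:G\to X$, some vertices $u,v$ satisfy
$$d_G(u,v)\ge c\log n\qquad\text{and}\qquad d(f(u),f(v))\le C\psi(n).$$

**Corollary 2.** For all sufficiently large $n$,
$$\frac{\log n}{\psi(n)}\lesssim \mathsf c(n)\lesssim\log n .$$
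More generally, for $0<\theta\le1$,
$$\frac{(\log n)^\theta}{\psi(n)}\lesssim\sup_{|Y|=n}\mathsf c(Y,d_Y^\theta)\lesssim(\log n)^\theta .$$

Thus finite metric spaces do not all embed into Hadamard spaces with distortion $O(\sqrt{\log n})$, or even $O((\log n)^{1-\varepsilon})$. For snowflakes, the exponent $\theta$ improves the exponent $\theta/2$ given by the grids of [EMN]. By contrast, the $\frac12$-snowflake of every finite metric space embeds almost isometrically into a space of nonnegative curvature [ANN].

**Corollary 3.** There is an infinite connected graph $Y$ of maximum degree $3$ such that every $1$-Lipschitz map $f$ from $Y$ to a Hadamard space satisfies, for all sufficiently large $t$,
$$\inf\{d(f(u),f(v)):\ d_Y(u,v)\ge t\}\lesssim\log t\,(\log\log t)^{3/2}.$$
In particular, $Y$ has compression exponent zero in every Hadamard space.

These results settle the exponent in the embedding problem, but leave a gap of $(\log\log n)^{1+o(1)}$. They do not produce expanders with respect to all Hadamard spaces, and Corollary 3 does not exclude coarse embeddings with very slowly growing compression.

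### Method and credit

Our argument shares some features with the parallel Douglas–Rachford method of Bergmann, Persch and Steidl [BPS]. They split an energy on a product of Hadamard manifolds into pieces in which each variable occurs once. They couple the pieces by projecting onto a diagonal, which means taking a Karcher mean. They prove nonexpansiveness for distance-like pieces, with no dependence on curvature, by combining the strong convexity of $d^2$ with Reshetnyak's quadrilateral inequality.

Our energy is likewise split, over many partitions, and each piece is the squared distance to a product of diagonals. Applied to the Karcher mean, the same two inequalities show that the columns of a square array have hardly more variance than a random transversal (Lemma 5). Yet if the transversals are made into cliques, two points of one column are at distance $2$. So graph distance doubles while variance barely grows. Iterating $k$ times in a covering graph gives distance $2^k$ and bounded variance. It remains to keep the graph small.

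Several ideas are borrowed:

- The replace-one argument in Lemma 5 comes from algorithmic stability [BE].
- Iterating a nearly lossless inequality over many scales goes back to Enflo [En2].
- Section 4 is a variant of the replacement product [RVW].
- Lemma 11 adapts Margulis's construction of graphs of large girth [Ma].

## 2. Inequalities in Hadamard spaces

Fix a Hadamard space $(X,d)$. The symbol $\mathbb E$ denotes a uniform average. We use two standard facts [St, Sections 2 and 4].

The first is Reshetnyak's inequality: for all $x,y,v,w\in X$,
$$d(x,v)^2+d(y,w)^2\le d(x,w)^2+d(y,v)^2+2\,d(x,y)\,d(v,w).\tag{1}$$

For the second, let $S$ be a finite set and $f:S\to X$. The function $z\mapsto\mathbb E_{s\in S}\,d(f(s),z)^2$ has a unique minimizer $p$, the *Karcher mean*. Denote its minimum by $\operatorname{Var}_S(f)$. Then
$$\mathbb E_{s\in S}\,d(f(s),z)^2\ge\operatorname{Var}_S(f)+d(z,p)^2\qquad(z\in X).\tag{2}$$
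From (2) and the triangle inequality,
$$2\operatorname{Var}_S(f)\le\mathbb E_{s,s'\in S}\,d(f(s),f(s'))^2\le4\operatorname{Var}_S(f).\tag{3}$$

For a finite set $V$, give $X^V$ the metric $d_2(f,f')=(\mathbb E_{v}\,d(f(v),f'(v))^2)^{1/2}$. If $\pi$ is a partition of $V$ into blocks of equal size, put
$$\mathcal E_\pi(f)=\mathbb E_{B\in\pi}\operatorname{Var}_B(f).$$
This is the squared $d_2$-distance from $f$ to the set of maps that are constant on each block. Hence
$$\mathcal E_\pi(f)\le2\mathcal E_\pi(f')+2d_2(f,f')^2.\tag{4}$$

**Lemma 4.** Suppose $y,y'\in X^b$ differ only in coordinate $i$, and let $p,p'$ be their Karcher means. Then
$$A:=d(y_i,p')^2+d(y_i',p)^2-d(y_i,p)^2-d(y_i',p')^2\le\frac2b\,d(y_i,y_i')^2 .$$

*Proof.* Apply (2) to $y$ with $z=p'$ and to $y'$ with $z=p$, and add. The terms with index different from $i$ cancel, leaving $2b\,d(p,p')^2\le A$. By (1), $A\le2d(y_i,y_i')\,d(p,p')$. Together these give $d(p,p')\le d(y_i,y_i')/b$. Substitute this into the upper bound for $A$. ∎

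**Lemma 5 (transversal inequality).** Let $B_1,\dots,B_b$ be disjoint nonempty finite sets, and let $f$ map their union to $X$. Let $S$ consist of one uniformly random point from each $B_i$, chosen independently. Then
$$\Big(1-\frac4b\Big)\,\frac1b\sum_{i=1}^b\operatorname{Var}_{B_i}(f)\le\mathbb E\operatorname{Var}_S(f).$$

*Proof.* Let $y_i$ be the image of the point chosen from $B_i$, and let $p$ be the Karcher mean of $(y_1,\dots,y_b)$. Fix $i$, replace $y_i$ by an independent copy $y_i'$, and let $p'$ be the new mean. The variables $y_i,y_i'$ are exchangeable, so Lemma 4 and (3) give
$$\mathbb E\,d(y_i,p')^2-\mathbb E\,d(y_i,p)^2\le\frac1b\,\mathbb E\,d(y_i,y_i')^2\le\frac4b\operatorname{Var}_{B_i}(f).$$
Since $p'$ is independent of $y_i$, we have $\mathbb E\,d(y_i,p')^2\ge\operatorname{Var}_{B_i}(f)$. Therefore
$$(1-4/b)\operatorname{Var}_{B_i}(f)\le\mathbb E\,d(y_i,p)^2.$$
Average over $i$. ∎

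We write $|u|$ for Hamming weight.

**Lemma 6 (Enflo).** If $f:\mathbb F_2^M\to X$ is $1$-Lipschitz for the Hamming metric, then $\operatorname{Var}_{\mathbb F_2^M}(f)\le M/4$.

*Proof.* Put $\ell(u)=\mathbb E_q\,d(f(q),f(q+u))^2$. Apply (1) to
$$x=f(q),\quad y=f(q+u),\quad w=f(q+u'),\quad v=f(q+u+u').$$
Bound the product term by $d(x,y)^2+d(v,w)^2$ and average over $q$. This gives $\ell(u+u')\le\ell(u)+\ell(u')$, so $\ell(u)\le|u|$. Thus $\mathbb E_u\ell(u)\le M/2$, and (3) finishes the proof. ∎

## 3. A tree of partitions

Fix an integer $k\ge1$. Let $b$ be the power of $2$ with $8k\le b<16k$, and set
$$H=kb\log_2b\asymp k^2\log(k+1).$$

Let $\Omega$ be a set of $b^2$ points. A *frame* is a partition of $\Omega$ into $b$ blocks of size $b$. For each frame $\pi$, fix an identification $\Omega\cong\{1,\dots,b\}\times\mathbb Z_b$ under which its blocks are the columns $\{i\}\times\mathbb Z_b$. For $c\in\Lambda:=\mathbb Z_b^{\,b}$, let $\pi^c$ be the frame with blocks
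$$\{(i,c_i+j):1\le i\le b\},\qquad j\in\mathbb Z_b .$$
Two properties are immediate.

- **(P1)** For uniform $c$, a uniform block of $\pi^c$ consists of independent uniform points, one from each block of $\pi$.
- **(P2)** Distinct points in a common block of $\pi$ never lie in a common block of $\pi^c$.

Consider the rooted tree whose nodes are the strings over $\Lambda$ of length at most $k$. Its set of leaves $T=\Lambda^k$ has size $2^H$. Choose any frame $\pi_\varnothing$ at the root and define $\pi_{tc}=(\pi_t)^c$. Write $x\sim_ty$ when $x,y$ lie in the same block of $\pi_t$.

Let $F$ be a free group whose basis includes a distinct letter $a_{t,B}$ for each nonroot node $t$ and each $B\in\pi_t$. The remaining basis letters are introduced in Section 4. Write $a_t(x)=a_{t,B}$, where $B$ is the block containing $x$. For $t=c_1\cdots c_j$, put
$$w_t(x)=a_{c_1}(x)\,a_{c_1c_2}(x)\cdots a_{c_1\cdots c_j}(x),\qquad w_\varnothing(x)=1 .$$

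### Variance stays bounded

Let $\phi:F\to\Gamma$ be a homomorphism. For $g\in\Gamma$ and $w\in F$, abbreviate $g\phi(w)$ to $gw$. Let $\tilde\pi_t$ be the partition of $\Omega\times\Gamma$ with blocks
$$\{(x,g\,w_t(x)^{-1}):x\in B\},\qquad B\in\pi_t,\ g\in\Gamma .$$
When $\Gamma$ is finite, write $\mathcal E_t=\mathcal E_{\tilde\pi_t}$.

**Proposition 7.** If $\Gamma$ is finite, then every $f:\Omega\times\Gamma\to X$ satisfies
$$\mathcal E_\varnothing(f)\le2\,\mathbb E_{t\in T}\,\mathcal E_t(f).$$

*Proof.* Fix a node $t$ that is not a leaf. The *sheets* $\{(x,g\,w_t(x)^{-1}):x\in\Omega\}$, for $g\in\Gamma$, partition $\Omega\times\Gamma$ into copies of $\Omega$. The partition $\tilde\pi_t$ consists of one copy of $\pi_t$ in each sheet.

For $x\in B\in\pi_{tc}$ we have $w_{tc}(x)^{-1}=a_{tc,B}^{-1}\,w_t(x)^{-1}$, and the first factor does not depend on $x\in B$. So $\tilde\pi_{tc}$ consists of one copy of $\pi_{tc}$ in each of the same sheets.

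Apply Lemma 5 and (P1) in each sheet to get
$$(1-4/b)\,\mathcal E_t(f)\le\mathbb E_{c\in\Lambda}\,\mathcal E_{tc}(f).$$
Iterate from the root, and use $(1-4/b)^k\ge1-4k/b\ge\frac12$. ∎

### Distance doubles at each level

Let $s$ be a node, of depth $|s|$. A *chain below $s$* from $x$ to $y$, of length $m$, is a sequence
$$x=x_0\sim_{t_1}x_1\sim_{t_2}\cdots\sim_{t_m}x_m=y$$
with specified leaves $t_i$, each having $s$ as a prefix. Put $w_t^s(x)=w_s(x)^{-1}w_t(x)$. The *word* of the chain is the ordered product
$$\prod_{i=1}^m w^s_{t_i}(x_{i-1})\,w^s_{t_i}(x_i)^{-1}\in F .$$
It involves only letters $a_{t,B}$ with $t$ strictly below $s$.

**Lemma 8.** Suppose $x\ne y$ and $x\sim_sy$. Every chain below $s$ from $x$ to $y$ whose word is $1$ has length at least $2^{k-|s|}$.

*Proof.* Use downward induction on $|s|$. The length is at least $1$ because $x\ne y$, which handles leaves.

Suppose $s$ is not a leaf, and take a shortest such chain. Cut it into *runs*, meaning maximal intervals of steps whose leaves descend from the same child of $s$. Consider a run from $u$ to $v$ belonging to the child $s'$. Since $w_t^s(\cdot)=a_{s'}(\cdot)\,w_t^{s'}(\cdot)$, its contribution to the word telescopes to
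$$a_{s'}(u)\;z\;a_{s'}(v)^{-1},\tag{5}$$
where $z$ is its word as a chain below $s'$. Write $z$ in reduced form.

Call the run *trivial* if $z=1$ and $u\sim_{s'}v$, in which case (5) equals $1$. Otherwise (5) is a nonempty reduced word, because $z$ contains no letter $a_{s',B}^{\pm1}$. Adjacent runs use disjoint sets of letters, so a product of consecutive nontrivial runs is also reduced.

A trivial run has $u\neq v$, since otherwise we could delete it. By induction its length is at least $2^{k-|s|-1}$. It therefore suffices to find two trivial runs.

There is at least one, since the total word is $1$. Suppose there is exactly one. Let $\alpha$ and $\beta$ be the reduced words contributed by the runs before and after it, so that $\beta=\alpha^{-1}$.

- If both are empty, the whole chain is one trivial run. Then $x\sim_{s'}y$ for a child $s'$ of $s$.
- Otherwise both are nonempty. Then $\alpha$ begins with $a_{s'}(x)$ and $\beta$ ends with $a_{s''}(y)^{-1}$, for some children $s',s''$ of $s$. Hence $a_{s'}(x)=a_{s''}(y)$, which means $s'=s''$ and $x\sim_{s'}y$.

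Both cases contradict (P2). ∎

## 4. Replacing vertices by cubes

Making every block of every leaf partition into a clique would give a graph whose degree is exponential in $H$. We lower the degree to $O(H)$ using Hamming cubes. This lengthens the relevant distances by a factor of order $H$, while Lemma 6 limits the cost in $X$ to order $\sqrt H$.

Put $M=6H$ and $Q=\mathbb F_2^M$. Choose a subspace $\mathcal C\subset Q$ of dimension $H$ whose nonzero vectors all have weight at least $H$. The usual greedy construction provides one. Indeed, a Hamming ball of radius $H$ has at most $(6e)^H<2^{5H}$ points, so the balls centred on a subspace of dimension less than $H$ do not cover $Q$, and an uncovered vector can be adjoined.

Since $|\mathcal C|=|T|$, we can fix a map $\tau:Q\to T$ that is a bijection on each coset of $\mathcal C$.

Complete the basis of $F$ with new letters $e_{x,K}$, for $x\in\Omega$ and $K\in Q/\mathcal C$. Write $e(x,q)=e_{x,q+\mathcal C}$. Given $\phi:F\to\Gamma$, define a graph $G_\Gamma$ on $\Omega\times Q\times\Gamma$ with two kinds of edges:

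- A *block edge* joins $(x,q,g)$ to $(y,q,\,g\,w_t(x)w_t(y)^{-1})$, where $t=\tau(q)$, $x\sim_ty$ and $x\ne y$.
- A *cube edge* joins $(x,q,g)$ to $(x,q',\,g\,e(x,q)e(x,q')^{-1})$, where $|q-q'|=1$.

Both relations are symmetric, and the graph is regular of degree $\Delta=M+b-1<7H$.

For fixed $q$, the block edges make each block of $\tilde\pi_{\tau(q)}$ a clique. The cube edges partition the vertex set into copies of the Hamming cube,
$$\{(x,q,g\,e(x,q)^{-1}):q\in Q\},\qquad x\in\Omega,\ g\in\Gamma,$$
which we call *cubes*. Since $e(x,q)$ depends on $q$ only through its coset,
$$(x,q,g)\text{ and }(x,q',g)\text{ lie in the same cube whenever }q-q'\in \mathcal C.\tag{6}$$

A *marked pair* is a pair of vertices $(x,q,g),(y,q,g)$ with $x\ne y$ and $x\sim_\varnothing y$.

**Proposition 9.** Let $\Gamma$ be finite. Suppose $f:G_\Gamma\to X$ maps adjacent vertices to points at distance at most $1$. Then the average of $d(f(u),f(v))^2$ over marked pairs is at most $100H$.

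*Proof.* Let $\bar f$ be equal, on each cube, to the Karcher mean of $f$ on that cube. Write $f_q=f(\cdot,q,\cdot)$, a map on $\Omega\times\Gamma$. By (6), the map $\bar f(\cdot,q,\cdot)$ depends only on the coset $K=q+\mathcal C$; call it $\bar f_K$. Put $\delta_q=d_2(f_q,\bar f_{q+\mathcal C})$. Lemma 6 gives
$$\mathbb E_{q\in Q}\,\delta_q^2\le M/4 .$$

The blocks of $\tilde\pi_{\tau(q)}$ are cliques, so $\mathcal E_{\tau(q)}(f_q)\le1$. By (4), $\mathcal E_{\tau(q)}(\bar f_K)\le2+2\delta_q^2$ for $q\in K$. Since $\tau$ maps $K$ bijectively onto $T$, Proposition 7 gives
$$\mathcal E_\varnothing(\bar f_K)\le4+4\,\mathbb E_{q\in K}\,\delta_q^2 .$$
Apply (4) once more and average over $q$. As $M\ge16$,
$$\mathbb E_{q\in Q}\,\mathcal E_\varnothing(f_q)\le8+10\,\mathbb E_{q\in Q}\,\delta_q^2\le8+\tfrac52M\le3M .$$
For each $q$, the marked pairs are exactly the pairs of distinct points in a block of $\tilde\pi_\varnothing$. By (3), the required average is at most $\frac b{b-1}\cdot12M\le100H$. ∎

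Now take $\Gamma=F$ with $\phi$ the identity, and put $L=2^{k-1}H$.

**Proposition 10.** In $G_F$, no path of length at most $L$ joins a marked pair.

*Proof.* Take a shortest path joining a marked pair. A *segment* is a maximal interval of consecutive cube edges. A segment that changes the second coordinate from $q$ to $q'$ multiplies the group coordinate by $e(x,q)e(x,q')^{-1}$. Call it *crossing* if $q-q'\notin \mathcal C$. Noncrossing segments leave the group coordinate unchanged.

Suppose there are $p\ge1$ crossing segments. The endpoints of the path have the same group coordinate, so
$$z_0\,\big(e_{x_1,K_0}e_{x_1,K_1}^{-1}\big)\,z_1\,\big(e_{x_2,K_1}e_{x_2,K_2}^{-1}\big)\cdots\big(e_{x_p,K_{p-1}}e_{x_p,K_p}^{-1}\big)\,z_p=1 .$$
Here $K_{i-1}\ne K_i$, and the $z_i$ are reduced words in the letters $a_{t,B}$. The left side must admit a cancellation. This forces $z_i=1$ and $x_i=x_{i+1}$ for some $1\le i<p$.

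The subpath between these two crossing segments then joins $(x_i,q,g)$ to $(x_i,q',g)$ for some $q,q'\in K_i$. It contains at least $|q-q'|$ cube edges. By the maximality of segments, it also contains a block edge. But by (6), its endpoints are joined by a path of exactly $|q-q'|$ cube edges. This contradicts minimality.

So there are no crossing segments. The block edges therefore form a chain below the root whose word is $1$. By Lemma 8 there are at least $2^k$ of them.

Two block edges cannot be adjacent on a shortest path, since they would lie in one clique. Hence successive block edges are separated by a noncrossing segment. Its endpoints are distinct, so their second coordinates differ by a nonzero element of $\mathcal C$, and its length is at least $H$. The whole path has length at least $(2^k-1)H+2^k>L$. ∎

## 5. A small finite quotient

**Lemma 11.** Let $\mathcal W$ be a set of at most $N$ nonidentity elements of a free group, each of length at most $\lambda$, where $P:=N\lambda\ge2$. There is a homomorphism $\phi$ to a finite group $\Gamma$ with $\log|\Gamma|\lesssim\log P$ and $\phi(w)\ne1$ for all $w\in\mathcal W$.

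*Proof.* By Sanov's theorem [Sa], the matrices
$$A=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad B=\begin{pmatrix}1&0\\2&1\end{pmatrix}$$
freely generate a subgroup of $SL_2(\mathbb Z)$. So do the conjugates $A^jBA^{-j}$, $j\ge1$.

At most $P$ basis letters occur in $\mathcal W$. Send the $j$th of them to $A^jBA^{-j}$, and all other letters to the identity. These matrices and their inverses have operator norm at most $27P^2$.

For $w\in\mathcal W$ with image $\hat w$, the matrix $\hat w-I$ has a nonzero entry, of absolute value at most $(28P^2)^\lambda$. Choose one such entry for each $w$. Their product is a nonzero integer of absolute value at most $(28P^2)^P$.

By Chebyshev's estimate $\sum_{p\le y}\log p\gtrsim y$ for $y\ge2$, some prime $p\lesssim P\log P$ does not divide this product. Reduce modulo $p$ and take $\Gamma=SL_2(\mathbb F_p)$, which has fewer than $p^3$ elements. ∎

**Proposition 12.** There is a homomorphism from $F$ to a finite group $\Gamma$ such that $\log|G_\Gamma|\lesssim L\log H$ and every marked pair in $G_\Gamma$ is at distance greater than $L$.

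*Proof.* Let $G_{\{1\}}$ be the graph on $\Omega\times Q$ obtained from the trivial group. Each directed edge carries the element of $F$ appearing in its definition, which has length at most $2k$. Each walk carries the product of these elements.

Let $\mathcal W$ consist of the elements carried by walks of length at most $L$ joining marked pairs of $G_{\{1\}}$. None of them is $1$, since such a walk would lift to $G_F$ and contradict Proposition 10. Apply Lemma 11 with
$$N=b^2\,2^M(\Delta+1)^L,\qquad\lambda=2kL .$$
Since $k,b\le H\le L$, $M=6H$ and $\Delta<7H$, we obtain
$$\log|G_\Gamma|=\log\big(b^22^M|\Gamma|\big)\lesssim L\log H.$$

A path of length at most $L$ joining a marked pair in $G_\Gamma$ would project to a walk carrying some $w\in\mathcal W$ with $\phi(w)=1$. There is no such $w$. ∎

## 6. Proofs of the main results

**Reduction to degree 3.** Take $G_\Gamma$ from Proposition 12. The two vertices of any marked pair lie in the same connected component. Otherwise a large multiple of the indicator function of a component would violate Proposition 9 with $X=\mathbb R$.

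Put $h=\lceil\log_2\Delta\rceil\asymp\log(k+1)$. Replace each vertex by a complete binary tree of depth $h$ rooted at that vertex. Replace each edge by a path of length $h$ between leaves of the two corresponding trees, using each leaf at most once. The new graph has maximum degree $3$. Distances between roots are multiplied by a factor between $h$ and $3h$, and the number of vertices is multiplied by $O(\Delta h)$.

If there are several components, link them in a row by single edges attached at distinct vertices of degree $2$. This changes no distance within a component. Call the resulting connected graph $Y_k$, and set
$$R_k=hL=2^{k-1}Hh.$$

There is a universal constant $C_1$ such that:

1. $\log|Y_k|\le C_1R_k$.
2. For every $1$-Lipschitz map $f$ from $Y_k$ to a Hadamard space, there are vertices $u,v$ with
$$d_{Y_k}(u,v)\ge R_k,\qquad d(f(u),f(v))\le30h\sqrt H\lesssim k\,(\log(k+1))^{3/2}.$$

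The first statement follows from Proposition 12. For the second, restrict $f$ to the roots, divide the target metric by $3h$, and apply Propositions 9 and 12.

**Proof of Theorem 1.** The sequence $R_k$ is increasing, $R_k\ge2^k$, and $R_{k+1}/R_k$ is bounded. Given a large $n$, choose the largest $k$ with $C_1R_k\le\log n$. Then $|Y_k|\le n$, $R_k\asymp\log n$ and $k\lesssim\log\log n$. Attach a pendant path at a vertex of degree $2$ to bring the number of vertices to $n$. Property 2 gives the theorem. ∎

**Proof of Corollary 2.** Let $G$ be the graph of Theorem 1. After rescaling the target, an embedding of $(G,d_G^\theta)$ with distortion $D$ satisfies
$$D^{-1}d_G(u,v)^\theta\le d(f(u),f(v))\le d_G(u,v)^\theta .$$
Such a map is $1$-Lipschitz for $d_G$. Theorem 1 therefore gives $D\ge(c\log n)^\theta/(C\psi(n))$.

For the upper bound, every $n$-point metric space embeds into Hilbert space with distortion $O(\log n)$ [Bo]. The $\theta$-snowflake of Hilbert space embeds isometrically into Hilbert space [Sc]. Composing these maps gives distortion $O((\log n)^\theta)$. ∎

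**Proof of Corollary 3.** Link $Y_1,Y_2,\dots$ in a row by single edges attached at distinct vertices of degree $2$. The resulting graph $Y$ contains each $Y_k$ isometrically. Given $t$, choose the least $k$ with $R_k\ge t$. Then $k\lesssim\log t$, and property 2 applied to $Y_k$ gives the claim. ∎

## References

[ANN] A. Andoni, A. Naor, O. Neiman, Snowflake universality of Wasserstein spaces, *Ann. Sci. Éc. Norm. Supér.* 51 (2018).

[BPS] R. Bergmann, J. Persch, G. Steidl, A parallel Douglas–Rachford algorithm for minimizing ROF-like functionals on images with values in symmetric Hadamard manifolds, arXiv:1512.02814.

[Bo] J. Bourgain, On Lipschitz embedding of finite metric spaces in Hilbert space, *Israel J. Math.* 52 (1985).

[BE] O. Bousquet, A. Elisseeff, Stability and generalization, *J. Mach. Learn. Res.* 2 (2002).

[En1] P. Enflo, On the nonexistence of uniform homeomorphisms between $L_p$-spaces, *Ark. Mat.* 8 (1969).

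[En2] P. Enflo, On a problem of Smirnov, *Ark. Mat.* 8 (1969).

[Es] A. Eskenazis, Average distortion embeddings, nonlinear spectral gaps, and a metric John theorem (after Assaf Naor), *Astérisque* 438 (2022); arXiv:2201.12620.

[EMN] A. Eskenazis, M. Mendel, A. Naor, Nonpositive curvature is not coarsely universal, *Invent. Math.* 217 (2019).

[Gr] M. Gromov, Random walk in random groups, *Geom. Funct. Anal.* 13 (2003).

[IN] H. Izeki, S. Nayatani, Combinatorial harmonic maps and discrete-group actions on Hadamard spaces, *Geom. Dedicata* 114 (2005).

[Ko] T. Kondo, CAT(0) spaces and expanders, *Math. Z.* 271 (2012).

[LLR] N. Linial, E. London, Y. Rabinovich, The geometry of graphs and some of its algorithmic applications, *Combinatorica* 15 (1995).

[Ma] G. A. Margulis, Explicit constructions of graphs without short cycles and low density codes, *Combinatorica* 2 (1982).

[MN] M. Mendel, A. Naor, Expanders with respect to Hadamard spaces and random graphs, *Duke Math. J.* 164 (2015).

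[RVW] O. Reingold, S. Vadhan, A. Wigderson, Entropy waves, the zig-zag graph product, and new constant-degree expanders, *Ann. of Math.* 155 (2002).

[Sa] I. N. Sanov, A property of a representation of a free group, *Dokl. Akad. Nauk SSSR* 57 (1947).

[Sc] I. J. Schoenberg, Metric spaces and positive definite functions, *Trans. Amer. Math. Soc.* 44 (1938).

[St] K.-T. Sturm, Probability measures on metric spaces of nonpositive curvature, *Contemp. Math.* 338 (2003).

[Wa] M.-T. Wang, A fixed point theorem of discrete group actions on Riemannian manifolds, *J. Differential Geom.* 50 (1998).
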